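\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\dL}{\mathbb L}\newcommand{\dM}{\mathbb M}\newcommand{\dD}{\mathbb D}\newcommand{\dT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Dir}{\mathrm{Dir}}\newcommand{\ch}{\mathrm{ch}}
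\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Doubly periodic monopoles, $q$-hypergeometric systems\\ and quantum $K$-theory of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct $tt^*$-geometry for the $q$-hypergeometric system of the $K$-theoretic $I$-function of any smooth projective toric variety. More precisely, we produce a solution of the generalized Bogomolny equations on $(\R\times T^2)^r$, smooth outside finitely many subgroups of real codimension three, whose twistor family of $q$-difference modules is the hypergeometric one. All values $q\in\C^*$ and all equivariant parameters occur. For non-degenerate level structures the solution is smooth everywhere. This proves, for these models, the existence of the three-dimensional $tt^*$-geometry predicted by Cecotti, Gaiotto and Vafa. The main tool is an $L^2$-Hodge theory for monopoles with Dirac singularities along an arrangement. It rests on a Hardy inequality which we derive from a superconformal unitarity bound.
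\end{abstract}

\tableofcontents

\section{Introduction}

The quantum $\cD$-module of a toric weak Fano manifold is a hypergeometric system. Reichelt and Sevenheck \cite[section 5]{RS} have shown that it underlies a variation of pure polarized non-commutative Hodge structures. In particular, the quantum product and the quantum connection are two aspects of one harmonic bundle on the K\"ahler moduli space. Their proof writes the system as the Fourier-Laplace transform of a Gau\ss-Manin system and applies a theorem of Sabbah \cite{Sa}.

In quantum $K$-theory, the differential equations in the K\"ahler parameters become $q$-difference equations (see \cite{IMT}). For a toric variety, Givental \cite{Gi} has found the analogues of the $I$-function and of the GKZ-system, and Ruan and Zhang \cite{RZ} have added a twist called the level. It is natural to ask whether these systems have a Hodge theory too. Here the role of harmonic bundles is played by monopoles on $\dM=\R\times T^2$. In one variable, Mochizuki \cite{Mo} has established a Kobayashi-Hitchin correspondence between such monopoles and $q$-difference modules, where $q$ is a function of the twistor parameter. In $r$ variables, Cecotti, Gaiotto and Vafa \cite{CGV} have argued on physical grounds that the vacua of a three-dimensional gauge theory form a generalized monopole on $\dM^r$. For the abelian theory attached to a toric variety, this monopole should be the Nahm transform of an explicit monopole of rank one.

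The method of \cite{RS} is not available for this problem, since the mirror potential is a sum of dilogarithms and does not define a Hodge module. The direct approach meets another difficulty. The rank one monopole is singular along an arrangement of submanifolds of codimension three. For $r\geq 2$ these submanifolds meet, and in general no flat metric makes them orthogonal. The formal identities of Hodge theory then say nothing about $L^2$-cohomology until one knows that the Dirac operators need no boundary condition along the strata.

In this paper we carry out the construction for all smooth projective toric varieties, without any positivity assumption on the anticanonical class. The result (theorem \ref{theo:main}) is a single hermitian bundle $E$ with a generalized monopole structure. For every twistor parameter $\lambda$ in the unit disc, the $q$-difference module defined by $E$ is the $q$-GKZ-system, with
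$$q=\exp\left(-4\pi\lambda/(1+\lambda^2)\right).$$
At $\lambda=0$ one obtains the algebra of the Bethe equations, which is the $K$-theoretic version of Batyrev's ring. We treat ordinary quantum $K$-theory, that is, level zero, as well as all levels satisfying a non-degeneracy condition.

The paper is organized as follows. In section \ref{sec:qGKZ} we describe the $q$-GKZ-system as the top cohomology of a $q$-de Rham complex, and we attach a rank one monopole to the toric data. Section \ref{sec:Hodge} contains the analysis. Its central points are a Hardy inequality for forms of one parity (lemma \ref{lem:Hardy}) and the resulting essential self-adjointness of the Dirac operators (proposition \ref{prop:esa}). In section \ref{sec:comparison} we identify the $L^2$-cohomology with the algebraic $q$-de Rham cohomology (theorem \ref{theo:comparison}). In section \ref{sec:Nahm} we let the K\"ahler parameters vary and prove the main theorem. As an algebraic consequence, the $q$-de Rham cohomology is concentrated in one degree and has constant dimension, also at roots of unity and at resonant equivariant parameters (corollary \ref{cor:rank}).

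We add some comments on earlier work. The rank one monopole and the idea of transforming it are taken from \cite{CGV}. The basic monopole on $\dM$ and the Nahm transform for $r=1$ go back to Cherkis and Ward \cite{CW}. Ferrari and Zhang \cite{FZ} have explained how difference modules arise from the cohomology of a twistor family of supercharges. The formal identities in lemma \ref{lem:Laplace} and in the proof of theorem \ref{theo:main} are those of hyperholomorphic bundles and of their Nahm transforms (\cite{Ve}, \cite{BJ}). The commutators in lemma \ref{lem:Hardy} belong to $N=4$ superconformal mechanics \cite{IKL}, and a relation between unitarity bounds and self-adjoint domains is discussed in \cite{SI}. To our knowledge, the self-adjointness along an arrangement, the comparison theorem and the existence theorem in several variables are new.

Let us also say what is not proved here. We work with the hypergeometric system. Just as for the GKZ-system of a variety which is not weak Fano, its rank may exceed that of $K^0(X)$, and we do not construct a metric on a smaller piece in that case. We also do not study the asymptotics of $E$ at infinity or near its singular locus, nor its uniqueness.

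\section{$q$-hypergeometric systems and abelian monopoles}
\label{sec:qGKZ}

\subsection{The $q$-GKZ-system and its lattices}

Let $X$ be a smooth projective toric variety, let $\dL=H_2(X,\Z)\cong\Z^r$, and let $D_1,\ldots,D_m\in\dL^\vee$ be the classes of the invariant prime divisors. We use only two properties of these data: the $D_i$ span $\dL^\vee_\R$, and there is $v_0\in\dL$ with $D_iv_0>0$ for all $i$. In particular, everything below applies to projective toric orbifolds as well. We write $u_+=\max(u,0)$.

\begin{definition}
\begin{enumerate}
\item A \emph{level} is a symmetric bilinear form $\kappa:\dL\times\dL\to\Z$, also seen as a map $\dL\to\dL^\vee$. It is \emph{non-degenerate} if for every $s\in\dL_\R\setminus\{0\}$ the vector $\sum_i(D_is)_+D_i-\kappa s$ lies outside the span of $\{D_i\,|\,D_is=0\}$. It is \emph{admissible} if it is zero or non-degenerate.
\item If $\kappa=0$, put $C=\{s\in\dL_\R\,|\,D_is\leq0\text{ for all }i\}$, and let $\cV\subset\dL$ be the set of primitive generators of the extremal rays of this pointed cone. If $\kappa$ is non-degenerate, put $C=\{0\}$ and $\cV=\emptyset$.
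\item A \emph{chamber} is a connected component of $\{u\in\dL^\vee_\R\,|\,u(v)\notin\Z\text{ for all }v\in\cV\}$.
\end{enumerate}
\end{definition}

By pairing with $s$, one sees that $\kappa$ is non-degenerate if $-\kappa$ or $\kappa-\sum D_i^2$ is positive definite. For $\mathbb P^{m-1}$, all levels other than $0$ and $m$ are non-degenerate. From now on, $\kappa$ is admissible.

Fix $q\in\C^*$, a square root of $q$, and equivariant parameters $\Lambda_1,\ldots,\Lambda_m\in\C^*$. We use monomials $P^a$ for $a\in\dL^\vee$ and $Q^d$ for $d\in\dL$, and we put
$$P_i=\Lambda_iP^{D_i},\qquad [z]_n=\prod_{k\leq n}(1-q^kz)\Big/\prod_{k\leq0}(1-q^kz)\quad(n\in\Z).$$
On $\C(P)[Q^\pm]$ we have commuting actions of $\dL$ and of $\dL^\vee$, given by
$$\sigma_df=\frac{Q^d\,q^{\kappa(d,d)/2}P^{\kappa d}}{\prod_i[P_i]_{D_id}}\,f(q^dP,Q),\qquad S^bf=P^bf(P,q^bQ).$$
For $\kappa=0$, the formal sum $\sum_d\sigma_d(1)$ is the $K$-theoretic $I$-function of \cite{Gi}. The factors involving $\kappa$ are those of \cite{RZ}, up to a rescaling of $Q$.

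\begin{definition}
\begin{enumerate}
\item Let $\cA$ be the algebra generated by the $Q^d$ and the $S^b$, with $S^bQ^d=q^{b(d)}Q^dS^b$. The \emph{$q$-GKZ-system} is $\cM=\cA/\sum_{d\in\dL}\cA\,\Box_d$, where
$$\Box_d=\prod_{D_id>0}\prod_{k=0}^{D_id-1}(1-q^{-k}\Lambda_iS^{D_i})-q^{\kappa(d,d)/2}Q^dS^{\kappa d}\prod_{D_id<0}\prod_{k=0}^{-D_id-1}(1-q^{-k}\Lambda_iS^{D_i}).$$
\item Let $\cR=\C[P^\pm,Q^\pm]$. For $u\in\dL^\vee_\R$, let $\cR_u$ be the $\C[Q^\pm]$-span of those $P^a$ with $(a+u)(v)<0$ for all $v\in\cV$. Put
$$\cN=\bigcup_{n\geq0}\sigma_{nv_0}\cR,\qquad\cN_u=\bigcup_{n\geq0}\sigma_{nv_0}\cR_u.$$
These are increasing unions, and they are stable under $\dL$. We write $\cM_u=H^r(\dL,\cN_u)$ for the module of coinvariants, and $\cN_u(Q)$, $\cM_u(Q)$ for the fibres at a point $Q\in(\C^*)^r$.
\end{enumerate}
\end{definition}

The objects with index $u$ do not change as $u$ varies in a chamber. The Koszul complex computing $H^\bullet(\dL,\cN_u)$ is a $q$-de Rham complex of the kind introduced by Aomoto \cite{Ao}. The next lemma shows that the $\cM_u$ should be seen as lattices for $\cM$. For a non-degenerate level they are all equal to $\cM$.

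\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item There is an isomorphism of $\cA$-modules $\cM\cong H^r(\dL,\cN)$.
\item The map $\cM_u\to\cM$ becomes an isomorphism after inverting the elements $1-q^nQ^v$ for $n\in\Z$ and $v\in\cV$. The operator $S^b$ induces an isomorphism $\cM_{u+b}\to\cM_u$.
\item Let $q=1$ and let $u$ lie in a chamber. If $\cM_u(Q)$ is finite-dimensional, then $H^j(\dL,\cN_u(Q))=0$ for $j\neq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item The module $\cR$ is free over $\cA$ with basis $1$. Sending $f\in\cN$ to $\sigma_{-nv_0}f$ for $n\gg0$ identifies the coinvariants of $\cN$ with the quotient of $\cR$ by the elements $f-\sigma_df$, where $f\in\cR\cap\sigma_{-d}\cR$. The numerator and the denominator of $\prod_i[P_i]_{D_id}$ are coprime, because no two $D_i$ are negatively proportional. Hence $\cR\cap\sigma_{-d}\cR$ is generated by the element $f_d$ obtained by applying the first term of $\Box_d$ to $1$. Finally, $f_d-\sigma_df_d=\Box_d\cdot1$.

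\item The module $\cR_u$ is defined by inequalities $a(v)<n_v$ with $n_v\in\Z$. Let $\cN'\subset\cN''$ be the modules belonging to two such systems, which differ by raising one $n_v$ by $1$. The quotient of the numerators is spanned by monomials with $a(v)=n_v$, and it is killed by each $P_i$ with $D_iv\neq0$. Thus $\sigma_v$ acts on $\cN''/\cN'$ as $q^{n_v}Q^v$. Since $\sigma_v$ acts trivially on cohomology, $1-q^{n_v}Q^v$ kills $H^\bullet(\dL,\cN''/\cN')$. Passing to the limit gives the first statement. The second is clear.

\item We may assume $u\in\frac1n\dL^\vee$. Let $\cB$ and $\cB'$ be the semigroup rings of the cone $\{a\,|\,a(v)\leq0\text{ for }v\in\cV\}$ with respect to $\dL^\vee$ and $\frac1n\dL^\vee$. Then $P^u\cR_u(Q)$ is a direct summand of the finite $\cB$-module $\cB'$, so it is a maximal Cohen-Macaulay module by Hochster's theorem \cite{Ho}. For $q=1$, the module $\cN_u(Q)$ is its localization at $\prod(1-P_i)$, and our complex is the Koszul complex of $r$ functions. By assumption these have finitely many common zeros. They therefore form a regular sequence at each of them.\qedhere
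\end{enumerate}
\end{proof}

\subsection{Generalized monopoles and twistor coordinates}

Let $\dM=\R\times(\R/2\pi\Z)^2$, with coordinates $x=(s,y,t)$. Put $\dM_\dL=\dL\otimes\dM$, so that $s$, $y$ and $t$ become vectors. Consider a hermitian bundle on an open subset of $\dM_\dL$, with a unitary connection $\nabla$ and self-adjoint endomorphisms $\Phi_v$ depending linearly on $v\in\dL_\R$. Put
$$X_v=\nabla_{v,s}+i\nabla_{v,y},\qquad Y_v=\nabla_{v,t}+\Phi_v.$$
For a unit vector $p=(p_1,p_2)\in\C^2$, put
$$X^p_v=p_1X_v+p_2Y_v^*,\qquad Y^p_v=p_1Y_v-p_2X_v^*,$$
where the star denotes the formal adjoint.

\begin{definition}
These data form a \emph{(generalized) monopole} if, for every $p$, all the operators $X^p_v$ and $Y^p_w$ commute with each other.
\end{definition}

Expanding in $p$, this amounts to
\begin{equation}\label{eq:Bogomolny}
[X_v,X_w]=[X_v,Y_w]=[Y_v,Y_w]=0,\quad [X_v,X_w^*]=[Y_v^*,Y_w],\quad [X_v,Y_w^*]=[X_w,Y_v^*].
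\end{equation}
For $r=1$ we get the Bogomolny equation $F_\nabla=i*\nabla\Phi$. In general, these are the three-dimensional $tt^*$-equations of \cite{CGV}. Tensor products of monopoles are monopoles, and so are pull-backs under translations and under homomorphisms of lattices.

Now let $|\lambda|<1$ and let $p$ be the positive unit multiple of $(1,\lambda)$. A function or section is called \emph{$\lambda$-holomorphic} if it is killed by all $X^p_v$ and $Y^p_v$. Put
$$\alpha=\frac{1-\lambda^2}{1+\lambda^2},\qquad\beta=\frac{-2\lambda}{1+\lambda^2},\qquad\zeta=\alpha s+iy+\beta t,\qquad q^{1/2}=e^{\pi\beta}.$$
Then $\zeta$ is $\lambda$-holomorphic. The number $\beta$ takes all values outside $(-\infty,-1]\cup[1,\infty)$, so $q^{1/2}$ takes all values in $\C^*$. Since $\re\alpha>0$, we can write $\re\alpha+i\re\beta=k(1+ic)^2$ with $k>0$ and $-1<c<1$. We put
$$P=e^\zeta,\qquad\tau=(t-cs)/2\pi,\qquad\gamma=k(1+c^2),$$
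so that $\log|P|=\gamma s+2\pi\tau\re\beta$. Hence $(P,\tau)$ identifies the covering of $\dM_\dL$ on which $t$ is single-valued with $(\C^*)^r\times\dL_\R$. The deck transformation $d\in\dL$ is $(P,\tau)\mapsto(q^dP,\tau+d)$. We write $T_d$ for the pull-back of sections under it.

A monopole thus gives a holomorphic bundle on each slice $\tau=\mathrm{const}$. Continuation of $\lambda$-holomorphic sections in the direction of $\tau$ identifies these bundles, as long as no singularity is met. Together with the $T_d$, this defines the $q$-difference module of the monopole at $\lambda$, as in \cite{Mo}.

\subsection{The monopole attached to toric data}
\label{subsec:abelian}

We need three monopoles of rank one.

The first is the Dirac monopole $\Dir$ on $\R^3\setminus\{0\}$, with $\Phi=-1/(2|x|)$. For $\lambda=0$ it has holomorphic frames $e_+$ and $e_-$, defined away from the negative and the positive $t$-axis, respectively. They satisfy
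\begin{equation}\label{eq:Dirac}
|e_+|^2=(|x|+t)/2,\qquad e_+=\tfrac12\zeta\,e_-.
\end{equation}
For general $\lambda$, the span of $X^p$ and $Y^p$ is obtained from that of $X$ and $Y$ by a rotation of $\R^3$. As $\Dir$ is invariant under rotations, we have the same picture, the axis being the line $\zeta=0$. By continuity in $\lambda$, the section $e_+$ is a frame on the side $\tau>0$.

The second is a smooth monopole $\cL_\kappa$ on $\dM_\dL$, defined for any level $\kappa$. On the covering it is the trivial bundle with
$$\nabla=d+\tfrac i{2\pi}\kappa(t,dy),\qquad\Phi=-\tfrac1{2\pi}\kappa s,\qquad (T_d\psi)(s,y,t)=e^{i\kappa(d,y)}\psi(s,y,t+2\pi d).$$
A direct calculation shows that
$$e_\kappa=\exp\tfrac1{2\pi}\left(\alpha\kappa(s,t)-\tfrac\beta2\kappa(s,s)+\tfrac\beta2\kappa(t,t)\right)$$
is $\lambda$-holomorphic, and that
\begin{equation}\label{eq:CS}
T_de_\kappa=q^{\kappa(d,d)/2}P^{\kappa d}e_\kappa,\qquad\log|e_\kappa|=\gamma\,\kappa(\tau,s)+2\pi kc\,\kappa(\tau,\tau).
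\end{equation}

The third is the monopole $\cL_\ch$ on $\dM\setminus\{0\}$ of \cite{CW} and \cite[section 6.1]{CGV}. Its Higgs field is
$$\Phi=\frac{s_+}{2\pi}-\frac1{4\pi}\sum_{n\in\Z^2\setminus\{0\}}\frac1{|n|}\,e^{-|n||s|+i(n_1y+n_2t)},$$
whose Laplacian is $2\pi\delta_0$. The closed form $*d\Phi$ has periods in $2\pi\Z$, so $i*d\Phi$ is the curvature of a unitary connection. We take the one whose holonomy becomes trivial for $s\to-\infty$. Near $0$, the monopole $\cL_\ch$ is the tensor product of $\Dir$ and a smooth monopole.

\begin{lemma}\label{lem:chiral}
There is a $\lambda$-holomorphic frame $e_\ch$ of $\cL_\ch$ on $\{-1<\tau<0\}$ whose continuation in $\tau$ has the following properties.
\begin{enumerate}
\item $T_ne_\ch=e_\ch/[P]_n$ for all $n\in\Z$.
\item For bounded $\tau$ and large $|s|$, we have $\log|e_\ch|=O(1+s_+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\{s\leq-1\}$, the monopole differs from the trivial one by terms of size $O(e^{-|s|})$. On $\{s\geq1\}$, it differs from $\cL_{-1}$ by constants and terms of size $O(e^{-|s|})$. The constants are absorbed by multiplying a frame with the exponential of a linear function of $s$ and $t$. To absorb the decaying terms on one slice, we have to solve an equation $\partial h/\partial\overline z=O(|z|^{\epsilon-1})$ with $\epsilon>0$, where $z=P^{\pm1}$ is the coordinate at the end in question. The Cauchy transform gives a solution which is continuous at $z=0$. Continuation over a bounded interval of $\tau$ changes it by $O(e^{-|s|})$.

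We obtain frames near $P=0$ and $P=\infty$ which satisfy 2. The first of them can be taken asymptotic to the unit section of the trivial monopole. These frames extend the line bundle on the slice $\C^*$ to $\mathbb P^1$. Let $e_\ch$ be the algebraic frame on $\mathbb P^1\setminus\{\infty\}$ which agrees with the first frame at $P=0$.

The section $T_{-1}e_\ch$ is a frame on $\{0<\tau<1\}$. By \eqref{eq:Dirac}, the ratio $T_{-1}e_\ch/e_\ch$ is holomorphic on $\C^*$, and its only zero is a simple one at $P=1$. It tends to $1$ at $0$ and has polynomial growth at $\infty$. Hence it equals $1-P$, and 1. follows.
\end{proof}

Choose \emph{masses} $\fm_1,\ldots,\fm_m\in\R^3$, and put
$$x_i=D_i(x)+\fm_i:\dM_\dL\to\dM,\qquad Z_i=\{x_i=0\},\qquad Z=\bigcup Z_i.$$
We assume that the masses are \emph{generic}, which means that $(D_i)_{i\in I}$ is linearly independent whenever $\bigcap_{i\in I}Z_i\neq\emptyset$. This excludes a locally finite union of affine subspaces of codimension at least three. The equivariant parameters at $\lambda$ are $\Lambda_i=e^{\zeta(\fm_i)}$.

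The K\"ahler parameters live on $\widehat\dM=\dL^\vee\otimes\dM$. We denote its points by $\xi=(\hat s,\hat y,\hat t)$ and its twistor coordinates by $(Q,\hat\tau)$. Consider the level $\tilde\kappa=\left(\begin{smallmatrix}\kappa&1\\1&0\end{smallmatrix}\right)$ on $\dL\oplus\dL^\vee$, and define
$$\cL=\cL_{\tilde\kappa}\otimes\bigotimes_ix_i^*\cL_\ch,\qquad e=e_{\tilde\kappa}\otimes\bigotimes_ix_i^*e_\ch.$$
Then $\cL$ is a monopole on $(\dM_\dL\setminus Z)\times\widehat\dM$. By \eqref{eq:CS} and lemma \ref{lem:chiral} we have
\begin{equation}\label{eq:deck}
T_d(fe)=(\sigma_df)\,e\quad(d\in\dL),\qquad T_b(fe)=(S^bf)\,e\quad(b\in\dL^\vee).
\end{equation}
Locally in $\xi$, we apply the gauge transformation $e^{-i\hat y(t)/2\pi}$. The restriction $\cL(\xi)$ to $\dM_\dL\times\{\xi\}$ is then obtained from $\cL(0)$ by adding the constants
\begin{equation}\label{eq:twist}
\tfrac i{2\pi}\left(\hat t(dy)-\hat y(dt)\right)\ \text{ to }\nabla,\qquad-\tfrac1{2\pi}\hat s\ \text{ to }\Phi.
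\end{equation}
In the directions of $\widehat\dM$, the connection is trivial and the Higgs field is $-s/2\pi$. Finally, we put
$$\Sigma=\bigcup_{v\in\cV}\{\xi\in\widehat\dM\,|\,\xi(v)=0\text{ in }\dM\}.$$
This set has codimension three, and it is empty for a non-degenerate level.

\section{Hodge theory along an arrangement of Dirac singularities}
\label{sec:Hodge}

In this section we show that the $L^2$-cohomologies of $\cL(\xi)$ for all twistor parameters are represented by one finite-dimensional space of harmonic forms. The letter $K$ denotes positive constants which may change from line to line.

\subsection{The twistor family of Dirac operators}

Fix a scalar product on $\dL_\R$ and an orthonormal basis, indexed by $a=1,\ldots,r$. A \emph{form} is a section of $\cL(\xi)$ with values in the exterior algebra on orthonormal generators $\theta_a,\eta_a$. A \emph{test form} is a smooth form with compact support disjoint from $Z$. We put
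$$d_p=\sum_a(\theta_aX_a^p+\eta_aY_a^p),\qquad\dD_p=d_p+d_p^*.$$
Then $d_p^2=0$. If $p$ corresponds to $\lambda$, we can regard $d_p$ as a twisted de Rham differential on differential forms modulo $d\zeta$.

\begin{lemma}\label{lem:Laplace}
On test forms, $\dD_p^2$ does not depend on $p$. It equals $\nabla^*\nabla+\sum_a\Phi_a^2$ plus a term of order zero which is linear in $F_\nabla$ and $\nabla\Phi$.
\end{lemma}

\begin{proof}
Write $d_p=\sum_j\vartheta_jW_j$, where $\vartheta_j$ runs over the generators. Then
$$\dD_p^2=\sum_jW_j^*W_j+\sum_{j,l}\vartheta_j\vartheta_l^*[W_j,W_l^*].$$
By \eqref{eq:Bogomolny} we have
$$[X_a^p,X_b^{p*}]=|p_1|^2[X_a,X_b^*]+|p_2|^2[Y_a^*,Y_b]=[X_a,X_b^*],$$
$$[X_a^p,Y_b^{p*}]=|p_1|^2[X_a,Y_b^*]-|p_2|^2[Y_a^*,X_b]=[X_a,Y_b^*],$$
and likewise for the other commutators. The same equations give
$$X_a^{p*}X_a^p+Y_a^{p*}Y_a^p=X_a^*X_a+Y_a^*Y_a=-\nabla_{a,s}^2-\nabla_{a,y}^2-\nabla_{a,t}^2+\Phi_a^2.\qedhere$$
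\end{proof}

We omit the index $p$ when it plays no role. For a real function $f$ we have $|[\dD,f]\psi|=|\nabla f||\psi|$.

\subsection{Essential self-adjointness}

We first look at the model transversal to a stratum of $Z$. Let $W$ be a euclidean space of dimension $k$, and let $D_1,\ldots,D_k$ be a basis of $W^\vee$, not necessarily orthogonal. Consider the monopole $\bigotimes D_i^*\Dir$ on $W\otimes\R^3$. Let $R$ be the distance to the origin, and let $N$ be the degree of forms.

\begin{lemma}\label{lem:Hardy}
In this model the following holds for test forms $\psi$.
\begin{enumerate}
\item If $\psi$ has only components with $N-k$ odd, then $\|\dD\psi\|\geq\|\psi/R\|$.
\item For any $\psi$ and $\epsilon>0$, we have $\int_{R<\epsilon}|\psi|^2\leq K\epsilon\,(\|\dD\psi\|^2+\|\psi\|^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $N=N_1+N_2$, where $N_1$ counts the $\theta_a$ and $N_2$ counts the $\eta_a$. Put
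$$J_0=\sum_a\left(-i(s_a\nabla_{a,y}-y_a\nabla_{a,s})-t_a\Phi_a\right),\qquad J=J_0-\tfrac12(N_1-N_2).$$
The operator $J_0$ generates the simultaneous rotation around the $t$-axis, and it does not depend on the basis of $W$. In the coordinates $D_i(x)$ it is a sum of $k$ operators, one for each Dirac monopole. Each of them has spectrum in $\frac12+\Z$, the section $e_+$ having eigenvalue $\frac12$. Thus
\begin{equation}\label{eq:spin}
2J\equiv N-k\pmod2.
\end{equation}

Let $d=\sum(\theta_aX_a+\eta_aY_a)$ and $d'=\sum(\theta_aY_a^*-\eta_aX_a^*)$ be the differentials for $p=(1,0)$ and $p=(0,1)$. We have $[J,d]=d/2$, so $J$ commutes with $\dD^2$, as does $N$. With $w_a=s_a+iy_a$, put
$$A=[d,R^2/2]=\sum(\theta_aw_a+\eta_at_a),\qquad A'=[d',R^2/2]=\sum(-\theta_at_a+\eta_a\overline w_a).$$
Then $\{A,A^*\}=\{A',A'^*\}=R^2$, and
$$\{d,A^*\}=\sum(\overline w_aX_a+t_aY_a)+2N_1+N_2,\qquad\{d',A'^*\}=-\sum(w_aX_a^*+t_aY_a^*)+N_1+2N_2.$$
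Adding the adjoints, we find
\begin{align*}
\{d,A^*\}+\{d^*,A\}&=-2J_0-3k+4N_1+2N_2=-2J+3(N-k),\\
\{d',A'^*\}+\{d'^*,A'\}&=\phantom{-}2J_0-3k+2N_1+4N_2=\phantom{-}2J+3(N-k).
\end{align*}
The Laplacians of the four differentials $d\pm A$ and $d'\pm A'$ are non-negative on test forms, and $d$ and $d'$ have the same Laplacian by lemma \ref{lem:Laplace}. On each joint eigenspace of $J$ and $N$ we conclude that
$$\|\dD\psi\|^2+\|R\psi\|^2\geq(2|J|+3|N-k|)\,\|\psi\|^2.$$
If $N-k$ is odd, the factor on the right is at least $4$, by \eqref{eq:spin}.

The model is invariant under scaling. Choose a radial gauge and write $\psi=R^{1-3k/2}\varphi$. By lemma \ref{lem:Laplace},
$$\|\psi\|^2=\int_0^\infty\|\varphi_R\|^2R\,dR,\qquad\|\dD\psi\|^2=\int_0^\infty\left(\|\partial_R\varphi_R\|^2+\frac{b(\varphi_R)}{R^2}\right)R\,dR,$$
where $b$ is a quadratic form on test forms on the unit sphere. Take $\varphi=g(R)\chi$ with $\|\chi\|=1$. Letting $g$ be a slowly varying function of $\log R$ shows that $b(\chi)=\nu^2$ for some $\nu\geq0$. Letting $g$ approach $R^\nu e^{-R^2/2}$, the quotient $(\|\dD\psi\|^2+\|R\psi\|^2)/\|\psi\|^2$ tends to $2(1+\nu)$. Hence $b(\chi)\geq1$ if $N-k$ is odd on $\chi$, and this proves 1.

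In general we have $b\geq0$. So $\|\dD\psi\|^2+\|\psi\|^2$ dominates the squared $H^1$-norm of the radial function $\|\varphi_R\|$ on $\R^2$. Now 2. follows from the embedding $H^1(\R^2)\subset L^4(\R^2)$.
\end{proof}

The constant $1$ in the first inequality is exactly what the next proof needs. The argument for the deficiency spaces is of the type used in \cite{KW}.

\begin{proposition}\label{prop:esa}
\begin{enumerate}
\item The operators $\dD_p$ are essentially self-adjoint on test forms. This holds for $\cL(\xi)$, for the above models, and for their products with a trivial monopole.
\item For $\cL(\xi)$ and $\chi\in C_c^\infty(\dM_\dL)$, multiplication by $\chi$ is a compact map from the domain of $\dD$ to $L^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider a point which lies on $Z_i$ exactly for $i\in I$, and split $\dL_\R=W\oplus\bigcap_{i\in I}\ker D_i$ orthogonally. Near this point, $\dD$ differs by a bounded operator from $\dD'+\dD''$. Here $\dD'$ is the operator of a model with $k=|I|$, and $\dD''$ has constant coefficients. The two act on different factors of a graded tensor product. Hence $\|(\dD'+\dD'')\psi\|^2=\|\dD'\psi\|^2+\|\dD''\psi\|^2$, and the sum is essentially self-adjoint if $\dD'$ is. In that case, every element of the maximal domain of $\dD$ which is supported near the point lies in the minimal domain. Using partitions of unity and cut-off functions at infinity, we are reduced to proving 1. for the models.

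We do this by induction on $k$. By what has just been said, the minimal and the maximal domain agree away from the origin. Let $u\in L^2$ satisfy $\dD u=\pm iu$. Write $u=u_1+u_0$, where $N-k$ is odd on $u_1$ and even on $u_0$. Then $\dD u_1=\pm iu_0$ and $\dD u_0=\pm iu_1$. Put $f=\min(R,1)$. The forms $fu_1$ and $f^2u_1$ lie in the minimal domain, because cutting them off at distance $\epsilon$ from the origin produces an error bounded by $K\|u\|_{L^2(R<2\epsilon)}$. Therefore
$$\|\dD(fu_1)\|^2=\re\langle\dD(f^2u_1),\dD u_1\rangle+\||\nabla f|u_1\|^2=-\|fu_1\|^2+\||\nabla f|u_1\|^2.$$
By lemma \ref{lem:Hardy}, 1., the left hand side is at least $\|fu_1/R\|^2\geq\||\nabla f|u_1\|^2$. It follows that $u_1=0$, and then $u_0=0$. This proves 1.

For 2., apply lemma \ref{lem:Hardy}, 2. in finitely many charts, first along the deepest strata of $Z$ and then successively along the others. We see that a set which is bounded in the graph norm has uniformly small mass near $Z\cap\mathrm{supp}\,\chi$. Away from $Z$ we use Rellich's lemma.
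\end{proof}

By lemma \ref{lem:Laplace}, the self-adjoint operators $\dD_p$ now have a common domain and a common kernel. Essential self-adjointness also implies that the minimal and the maximal closed extension of $d_p$ coincide \cite[section 3]{BL}. Hence $d_p$ and $d_p^*$ may be understood in the sense of distributions outside $Z$, and they are adjoint to each other.

\subsection{Estimates at infinity}

Fix a smooth convex function $\phi$ with $\phi(u)=u_+$ for $|u|\geq1$. Put
$$\rho(s)=\sum_i\phi(D_is)\quad\text{if }\kappa=0,\qquad\rho(s)=\sum_i\left(\phi(D_is)+\phi(-D_is)\right)\quad\text{otherwise}.$$
This function is convex and Lipschitz, and $1+\rho$ is comparable to $1+\mathrm{dist}(s,C)$. For $n\geq0$, let $\dD_{(n)}$ be the sum of $e^{-n\rho}d_pe^{n\rho}$ and its adjoint. It is a bounded symmetric perturbation of $\dD_{(0)}=\dD_p$.

\begin{proposition}\label{prop:infinity}
The following holds for each $n$, locally uniformly in $\xi\in\widehat\dM\setminus\Sigma$.
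\begin{enumerate}
\item For every $M$ there is $\rho_0$ such that $\|\dD_{(n)}\psi\|\geq M\|\psi\|$ if $\psi$ is supported in $\{\rho>\rho_0\}$.
\item There are $\delta>0$ and a compact set such that $\|\dD_{(n)}\psi\|\geq\delta\|\psi\|$ if $\psi$ is supported outside this set.
\item The operator $\dD_{(n)}$ is Fredholm. Let $w$ be any positive multiple of $\rho$, or a small positive multiple of $|s|$. Then for $\psi$ in the domain of $\dD$ we have
$$\|e^w\psi\|\leq K(\|e^w\dD_{(n)}\psi\|+\|\psi\|).$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v\in\dL_\R$ be a unit vector. Take it as the first basis vector and write $\dD=\dD'+\dD''$, where $\dD'$ consists of the terms with $a=1$. The anticommutator $\{\dD',\dD''\}$ has order zero, and it involves only those components of $F_\nabla$ and $\nabla\Phi$ which have an index $v$. The factors $x_i^*\cL_\ch$ with $D_iv=0$ do not contribute to these components. If they are bounded by $\epsilon$ on the support of $\psi$, then dropping $\|\dD''\psi\|^2$ gives
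\begin{equation}\label{eq:direction}
\|\dD\psi\|^2\geq\|\nabla_{v,y}\psi\|^2+\|\nabla_{v,t}\psi\|^2+\|\Phi_v\psi\|^2-K\epsilon\|\psi\|^2.
\end{equation}
We glue such estimates by means of the identity
$$\|\dD_{(n)}\psi\|^2=\sum_j\|\dD_{(n)}(\chi_j\psi)\|^2-\sum_j\||\nabla\chi_j|\psi\|^2\qquad\Big(\sum_j\chi_j^2=1\Big).$$
\begin{enumerate}
\item We may assume $n=0$. We use a partition of unity subordinate to unit balls in the variable $s$. For a ball with centre $s$, it is enough to find $v$ such that $|\Phi_v|\geq\rho/K-K$, and such that the ball stays at a fixed distance from all $Z_i$ with $D_iv\neq0$. Under the second condition, $\epsilon$ is bounded and
$$2\pi\Phi_v=\sum_i(D_is)_+D_iv-\kappa(s,v)+O(1).$$
If $\kappa$ is non-degenerate, the definition provides a vector $v$ which works far out in a conical neighbourhood of any given direction. Finitely many such neighbourhoods cover $\dL_\R\setminus\{0\}$.

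Let $\kappa=0$. Fix a large constant $K_1$, let $I=\{i\,|\,|D_is|\leq K_1\}$, and let $s'$ be the orthogonal projection of $s$ to $\bigcap_{i\in I}\ker D_i$. Then $s-s'$ is bounded. Take a unit vector $v$ such that $D_iv$ and $D_is'$ have the same sign in $\{-,0,+\}$ for all $i$, using one fixed vector for each pattern of signs. Then $2\pi\Phi_v=\sum_i(D_is')_+D_iv+O(1)\geq\rho/K-K$.

\item For non-degenerate $\kappa$ this is contained in 1., so let $\kappa=0$. For $v\in\cV$, let $U_v$ be the open cone on which $D_is<-\epsilon_0|s|$ for all $i$ with $D_iv\neq0$. For small $\epsilon_0>0$, these cones cover $C\setminus\{0\}$: write $s\in C$ as a non-negative combination of $\cV$ and take the $v$ with the largest coefficient. Hence they cover each set $\{\rho\leq\rho_1\}$ up to a compact subset.

Far out in $U_v$, the function $\rho$ is constant in the direction $v$. So \eqref{eq:direction} holds for $\dD_{(n)}$ and the direction $v/|v|$. Moreover, the factors $x_i^*\cL_\ch$ with $D_iv\neq0$ are exponentially close to the trivial monopole there. Thus $\epsilon\to0$, and along the translates of the two-torus $v\otimes T^2$ the connection and $\Phi_v$ converge to the constants \eqref{eq:twist}. Fourier expansion on these tori gives
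$$\|\dD_{(n)}\psi\|^2\geq\left(\frac{\mathrm{dist}(\xi(v),0)^2}{4\pi^2|v|^2}-o(1)\right)\|\psi\|^2.$$
The constant is positive since $\xi\notin\Sigma$. We glue these estimates and the one from 1. For this we use functions of $s/|s|$, together with a function of $\rho$ which varies slowly between $\rho_0$ and some $\rho_1\gg\rho_0$. All their gradients are as small as we like outside a compact set.

\item The Fredholm property follows from 2. and proposition \ref{prop:esa}, 2. For the estimate, apply 1. with $M>\sup|\nabla w|$ in the first case, and 2. with $\sup|\nabla w|<\delta$ in the second, to the form $\chi e^{\min(w,l)}\psi$. Here $\chi$ is a cut-off function supported in the relevant region, and $w$ is bounded on the set where $\chi\neq1$. Then let $l\to\infty$.\qedhere
\end{enumerate}
\end{proof}

A form $\psi$ is called \emph{tempered} if $\psi$ and $d_p\psi$ lie in $e^{n\rho}L^2$ for some $n$. For $\xi\notin\Sigma$, put $E_\xi=\ker\dD$. By the last proposition, elements of $E_\xi$ can be paired with tempered forms. So the orthogonal projection $\Pi$ to $E_\xi$ extends to them.

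\begin{corollary}\label{cor:Hodge}
For every $p$, the map $\Pi$ identifies the $d_p$-cohomology of tempered forms with the finite-dimensional graded space $E_\xi$.
\end{corollary}

\begin{proof}
Since $\dD_{(n)}$ is Fredholm, the cohomology of $d_p$ on $e^{n\rho}L^2$ is represented by $e^{n\rho}\ker\dD_{(n)}$. This space lies in $L^2$ by proposition \ref{prop:infinity}, 3. Hence each tempered class comes from $L^2$-cohomology, which is $E_\xi$. On the other hand, any $\varphi\in E_\xi$ is coclosed and lies in $e^{-n\rho}L^2$ for all $n$. So $\Pi$ vanishes on the differentials of tempered forms, and $E_\xi$ injects into the tempered cohomology.
\end{proof}

\section{$L^2$-cohomology and $q$-de Rham cohomology}
\label{sec:comparison}

We now fix $\lambda$ with $|\lambda|<1$, and a point $\xi=(Q,\hat\tau)$ of the covering of $\widehat\dM$. For $\tau_0\in\dL_\R$, put
$$e_{\tau_0}=e\Big/\prod_i[P_i]_{-j_i-1},\qquad j_i=\lfloor D_i\tau_0+\tau(\fm_i)\rfloor.$$
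Call $i$ \emph{active} at $\tau_0$ if $D_i\tau_0+\tau(\fm_i)$ is an integer. For $\tau$ close to $\tau_0$, only the active $Z_i$ are met. They intersect the slice $\tau=\tau_0$ in the hypersurfaces $H_i=\{P_i=q^{j_i}\}$.

Consider a small ball whose centre lies on the active $H_i$ with $i\in I$, and which keeps a fixed distance from the other active ones. By \eqref{eq:Dirac}, \eqref{eq:CS} and lemma \ref{lem:chiral}, on this ball we have
\begin{equation}\label{eq:localframe}
e_{\tau_0}=e'\otimes\bigotimes_{i\in I}x_i^*e_+,\qquad\big|\log|e'|-\gamma\,\hat\tau(s)\big|\leq K(1+\rho).
\end{equation}
Here $e'$ is a $\lambda$-holomorphic frame of a smooth monopole, and $K$ does not depend on the centre.

Let $f\in\cN_{\hat\tau}$. We can choose a point $\tau_0$ without active indices, far enough in the direction $-v_0$, such that $fe\in\cR_{\hat\tau}\,e_{\tau_0}$. Let $\chi$ be a bump function of integral one near $\tau_0$. Using coordinates $\tau_1,\ldots,\tau_r$ given by a basis of $\dL$, we put
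\begin{equation}\label{eq:psi}
\psi_f=\sum_{d\in\dL}T_d\left(fe\,\chi(\tau)\,d_p\tau_1\wedge\ldots\wedge d_p\tau_r\right).
\end{equation}
This is a closed form of degree $r$ on $\dM_\dL$. It is tempered by \eqref{eq:localframe}, because $a+\hat\tau$ is negative on $C\setminus\{0\}$ for each monomial $P^a\in\cR_{\hat\tau}$.

\begin{theorem}\label{theo:comparison}
Suppose that $\hat\tau$ lies in a chamber. Then the cohomology of tempered forms is isomorphic to $H^\bullet(\dL,\cN_{\hat\tau}(Q))$. In degree $r$, the class of $f$ in $\cM_{\hat\tau}(Q)$ corresponds to the class of $\psi_f$.
\end{theorem}

The proof needs two Poincar\'e lemmas, one at the singularities and one at infinity. The first uses Kronheimer's lift of a Dirac singularity to $\C^2$ \cite{Kr}.

\begin{lemma}\label{lem:localPoincare}
Consider on $(\R^3)^r$ an exterior product of Dirac monopoles and trivial monopoles. Let $B'\Subset B$ be balls around $0\in\R^3$, and let $\psi$ be a closed $L^2$-form on $B^r$.
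\begin{enumerate}
\item If $\psi$ has positive degree, then on $B'^r$ it has a primitive of norm at most $K\|\psi\|$.
\item If $\psi$ has degree zero, then it is the product of the sections $e_+$ and of a holomorphic function of $\zeta$. Near $0$, this function is bounded by $K\|\psi\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a rotation we may assume $\lambda=0$. First let $r=1$. Consider the Hopf map $(z_1,z_2)\mapsto(\zeta,t)=(2z_1z_2,|z_1|^2-|z_2|^2)$. We pull back forms, take their part of type $(0,\bullet)$, and send $e_+$ to $z_1$. This identifies our complex with the part of the Dolbeault complex of a punctured ball in $\C^2$ which has weight one under $(z_1,z_2)\mapsto(e^{i\vartheta}z_1,e^{-i\vartheta}z_2)$. For the trivial monopole we get the part of weight zero.

The forms $\overline\partial\,\overline\zeta$ and $\overline\partial t$ are orthogonal, with length comparable to $|z|$. The measure of $\R^3$ corresponds to a multiple of $|z|^2\,d\mathrm{vol}$. Hence the squared norm in degree $j$ is equivalent to $\int|\omega|^2|z|^{2-2j}$. For $j\geq1$, a form of finite norm is therefore square integrable. If it is closed on the punctured ball, then it is closed on the ball. H\"ormander's theorem \cite{Hor} and averaging over the circle give a primitive with an $L^2$-bound, and this bound controls our norm in degree $j-1\leq1$. In degree zero, Hartogs' theorem shows that the kernel consists of holomorphic functions of $z_1z_2$, multiplied by $z_1$ in the case of weight one.

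Thus the maximal Hilbert complex on $B'$ has closed range and has cohomology only in degree zero. The same holds for a tensor product of such complexes, since its Laplacian is the sum of the Laplacians of the factors. It remains to check that $\psi$, restricted to $B'^r$, lies in the domain of the tensor product. Cut off $\psi$ outside $B'^r$. By proposition \ref{prop:esa}, the result is a limit of test forms in the graph norm of $d_p$, and restrictions of test forms do lie in this domain.
\end{proof}

Let $\cD^\bullet$ be the complex of $(0,\bullet)$-forms $\omega$ on $(\C^*)^r$ such that, for some $n$, both $\omega$ and $\overline\partial\omega$ are square integrable after multiplication by $e^{\gamma\hat\tau(s)-n\rho(s)}$. Here we use an invariant metric and put $s=\gamma^{-1}\log|P|$.

\begin{lemma}\label{lem:Dolbeault}
If $\hat\tau$ lies in a chamber, then $H^0(\cD^\bullet)=\cR_{\hat\tau}(Q)$, and $H^j(\cD^\bullet)=0$ for $j>0$.
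\end{lemma}

\begin{proof}
Expand $\omega=\sum_aP^a\omega_a(s)$. On the summand $a$, the operator $\overline\partial$ is a constant multiple of the de Rham differential of $\R^r$. The norm is $\|e^{w_a}\omega_a\|$, where $w_a=\gamma(a+\hat\tau)(s)-n\rho(s)$. Suppose that $\partial_vw_a\geq\delta>0$ everywhere for some unit vector $v$. Then integration along the half-lines in the direction $v$ is a contracting homotopy of norm at most $K/\delta$.

For fixed $n$, this applies with a uniform $\delta$ in two cases. The first is that $|a|$ is large, and we take the direction of $a$. The second is that $(a+\hat\tau)(v)>0$ for some $v\in\cV$. There we use that $\partial_v\rho\leq0$ and $\hat\tau(v)\notin\Z$.

Only finitely many $a$ remain, and they satisfy $P^a\in\cR_{\hat\tau}$. For any such $a$ we can enlarge $n$ so that $w_a$ tends to $-\infty$ linearly. The constants then have finite norm, which gives the statement on $H^0$. Moreover, $w_a$ is concave, so its radial derivative is at most $-\delta'<0$ outside a ball. A closed form of positive degree can be changed by an exact form with compact support so that it vanishes on a large ball. Integrating it along the rays from the origin gives a primitive. This primitive has finite norm, because the weight decreases exponentially along the rays.
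\end{proof}

\begin{proof}[Proof of the theorem]
Consider the map $\tau:\dM_\dL\to\dT=\dL_\R/\dL$. Let $\cC^\bullet$ be the complex of sheaves on $\dT$ of those forms which are tempered locally over $\dT$. These sheaves are fine. As $\dT$ is compact, their global sections are the tempered forms.

\emph{Step 1.} We claim that for every $\tau_0$ the map $\cD^\bullet\to\cC^\bullet_{\tau_0}$, $\omega\mapsto\omega\,e_{\tau_0}$, is a quasi-isomorphism.

We first show that its cone is uniformly locally exact in the following sense. For each small $\epsilon>0$ there are $\epsilon'>0$ and $K$ such that, for any $P^0$, a cocycle on the $\epsilon$-neighbourhood of $(P^0,\tau_0)$ has a primitive on the $\epsilon'$-neighbourhood, with a loss in norm of at most $Ke^{K\rho}$.

To see this, fix scales $\epsilon\gg\epsilon_0\gg\ldots\gg\epsilon_{m+1}=\epsilon'$. For some $l\leq m$, no active $H_i$ has distance from $P^0$ in $(\epsilon_{l+1},\epsilon_l]$. Let $I$ be the set of those at distance at most $\epsilon_{l+1}$. Since the masses are generic and $\epsilon$ is small, the $D_i$ with $i\in I$ are linearly independent. So these $H_i$ have a common point within $K\epsilon_{l+1}$ of $P^0$. Complete $(D_i)_{i\in I}$ to a basis of $\dL^\vee_\R$. In the corresponding coordinates around the common point, \eqref{eq:localframe} identifies our complex with that of lemma \ref{lem:localPoincare}. This identification holds on a ball of radius comparable to $\epsilon_l$. After taking out the factor $e^{\gamma\hat\tau(s)}$, it distorts norms by at most $Ke^{K\rho}$. That lemma and the usual $L^2$-Dolbeault lemma give the local exactness.

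The terms of the cone are modules over the functions of $P$ which are bounded together with their gradients. We can therefore run the usual \v Cech argument for fine resolutions, using covers of $(\C^*)^r$ by balls of fixed radius and bounded multiplicity. It involves finitely many refinements. Each of them shrinks the neighbourhood of $\tau_0$ and increases $n$ by a fixed amount. Hence the cone is exact, which proves the claim.

\emph{Step 2.} By step 1 and lemma \ref{lem:Dolbeault}, the complex $\cC^\bullet$ resolves a sheaf $\cF$ with stalks $\cF_{\tau_0}=\cR_{\hat\tau}(Q)\,e_{\tau_0}$. By \eqref{eq:deck}, $\cF$ is a subsheaf of the local system $\cG$ on $\dT$ defined by the $\dL$-module $\cN_{\hat\tau}(Q)$. For $h\geq0$, let $\cF^h\subset\cG$ be the subsheaf with stalks $\cF^h_{\tau_0}=\cF_{\tau_0-hv_0}$. Since all $D_iv_0$ are positive, these subsheaves increase with $h$, and their union is $\cG$.

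For $0\leq h\leq h_1$, the $\cF^h$ form a sheaf $\widetilde\cF$ on $\dT\times[0,h_1]$. It is isomorphic to the pull-back of $\cF$ under $(\tau,h)\mapsto\tau-hv_0$, and it contains the pull-back of $\cF$ under the projection. For both pull-backs, restriction to a slice $h=\mathrm{const}$ is an isomorphism on cohomology. At $h=0$ the inclusion is the identity. It follows that $H^\bullet(\dT,\cF)\to H^\bullet(\dT,\cF^{h_1})$ is an isomorphism. Cohomology on a compact space commutes with filtered colimits, so that
$$H^\bullet(\dT,\cF)=H^\bullet(\dT,\cG)=H^\bullet(\dL,\cN_{\hat\tau}(Q)).$$
Finally, $\psi_f$ represents the product of the local section $fe$ with the compactly supported orientation class of a small ball in $\dT$. In $H^r(\dT,\cG)$ this is the class of $f$ in the coinvariants.
\end{proof}

\begin{corollary}\label{cor:vanishing}
For all $\xi\in\widehat\dM\setminus\Sigma$, the space $E_\xi$ is concentrated in degree $r$. Its dimension $\mu$ does not depend on $\xi$.
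\end{corollary}

\begin{proof}
Take $\lambda=0$, so that $q=1$ and $\hat\tau=\hat t/2\pi$. If $\hat\tau$ lies in a chamber, the first statement follows from corollary \ref{cor:Hodge}, theorem \ref{theo:comparison} and lemma \ref{lem:algebra}, 3.

Otherwise, let $\xi'$ be obtained from $\xi$ by adding to $\hat\tau$ a small vector $u$ such that $\hat\tau+u$ lies in a chamber. By \eqref{eq:twist}, the differential at $\xi'$ is $e^{u(s)}d_pe^{-u(s)}$. The elements of $E_\xi$ decay exponentially by proposition \ref{prop:infinity}, 3. So $e^{u(s)}E_\xi$ consists of closed $L^2$-forms at $\xi'$, and $e^{-u(s)}E_\xi$ consists of coclosed ones. These two spaces are paired perfectly. Hence $E_\xi$ injects into the cohomology at $\xi'$, and it is concentrated in degree $r$ as well.

Up to sign, $\dim E_\xi$ is now the index of $\dD$ as an operator from even to odd forms. This index is constant on the connected set $\widehat\dM\setminus\Sigma$.
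\end{proof}

\section{The Nahm transform and $tt^*$-geometry}
\label{sec:Nahm}

By \eqref{eq:twist}, the operator $\dD$ is locally an affine function of $\xi$ with bounded linear part. Zero is an isolated point of its spectrum, of constant finite multiplicity $\mu$, or does not belong to the spectrum if $\mu=0$. The spaces $E_\xi$ therefore form a smooth vector bundle $E$ on $\widehat\dM\setminus\Sigma$. We equip it with the $L^2$-metric, which is positive definite, and with
$$\widehat\nabla=\Pi\circ d_\xi,\qquad\widehat\Phi_b=-\tfrac1{2\pi}\,\Pi\circ b(s)\quad(b\in\dL^\vee_\R).$$
We can now state the main result.

\begin{theorem}\label{theo:main}
Let $X$ be a smooth projective toric variety, let $\kappa$ be an admissible level, and choose generic masses.
\begin{enumerate}
\item The triple $(E,\widehat\nabla,\widehat\Phi)$ is a generalized monopole on $\widehat\dM\setminus\Sigma$.
\item Let $|\lambda|<1$, and put $q=e^{-4\pi\lambda/(1+\lambda^2)}$ and $\Lambda_i=e^{\zeta(\fm_i)}$. For $f\in\cN$, the formula $\Psi(f)=\Pi\psi_f$ defines a $\lambda$-holomorphic section of $E$ on the set of those $(Q,\hat\tau)$ outside $\Sigma$ for which $f\in\cN_{\hat\tau}$. We have $T_b\Psi(f)=\Psi(S^bf)$ for $b\in\dL^\vee$.
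\item For every $u$ in a chamber, $\Psi$ induces an isomorphism
$$\cO^{an}_{(\C^*)^r}\otimes_{\C[Q^\pm]}\cM_u\stackrel{\cong}{\longrightarrow}\cO\left(E_{|\hat\tau=u}\right).$$
Thus the $q$-difference module of $E$ at $\lambda$ is the $q$-GKZ-system of $X$ with its lattices $\cM_u$.
\item The rank $\mu$ of $E$ is the number of solutions $P\in(\C^*)^r$, with all $P_i\neq1$, of the Bethe equations
$$Q^dP^{\kappa d}=\prod_i(1-P_i)^{D_id}\qquad(d\in\dL)$$
for general $Q$, where $\Lambda$ is taken at $\lambda=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\varphi$ be a smooth local section of $E$. Differentiate the equation $\dD\varphi=0$ with respect to $\xi$ and apply proposition \ref{prop:infinity}, 3. inductively. We see that all derivatives of $\varphi$ are locally bounded in $e^{-n\rho-\epsilon|s|}L^2$, for every $n$ and some $\epsilon>0$. This justifies the differentiations below.

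Fix $p$, and let $V$ be one of the operators $X^p_b$, $Y^p_b$ of $\cL$ in the directions of $\widehat\dM$. The corresponding operator of $E$ is $\widehat V=\Pi V$. Since $\cL$ is a monopole on the product, $V$ commutes with $d_p$, and its formal adjoint $V^*$ commutes with $d_p^*$. We claim that
\begin{equation}\label{eq:project}
\widehat V\,\Pi\psi=\Pi\,V\psi
\end{equation}
for every family $\psi$ of $d_p$-closed forms which depends smoothly on $\xi$ in some $e^{n\rho}L^2$.

Indeed, put $\psi'=\psi-\Pi\psi$. Then $\langle\psi',\varphi\rangle$ vanishes identically in $\xi$. Applying the vector field underlying $V$ gives $\langle V\psi',\varphi\rangle=\langle\psi',V^*\varphi\rangle$. The form $V^*\varphi$ is coclosed and lies in all $e^{-n\rho}L^2$, while $\psi'$ is exact by corollary \ref{cor:Hodge}. So both sides vanish, which is \eqref{eq:project}.
\begin{enumerate}
\item Let $V_1$, $V_2$ be two such operators for the same $p$. Then $V_2\varphi$ is closed, and \eqref{eq:project} gives $\widehat V_1\widehat V_2\varphi=\Pi V_1V_2\varphi$. As $V_1$ and $V_2$ commute, so do $\widehat V_1$ and $\widehat V_2$. Clearly $\widehat\nabla$ is unitary and the $\widehat\Phi_b$ are self-adjoint.

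\item The section $fe$ is $\lambda$-holomorphic on the product, and the other factors in \eqref{eq:psi} do not depend on $\xi$. Hence $V\psi_f=0$, and $\widehat V\Psi(f)=0$ by \eqref{eq:project}. The set of those $\tau_0$ with $fe\in\cR\,e_{\tau_0}$ is stable under translation in the direction $-v_0$, and any two of its points are joined within it after such a translation. Changing the bump function therefore alters $\psi_f$ by an exact tempered form, so $\Psi(f)$ is well defined. The formula for $T_b$ follows from \eqref{eq:deck}.

\item By theorem \ref{theo:comparison} and corollaries \ref{cor:Hodge} and \ref{cor:vanishing}, the map $\Psi$ gives an isomorphism $\cM_u(Q)\to E_{(Q,u)}$ for every $Q$, and $H^j(\dL,\cN_u(Q))=0$ for $j\neq r$. Fix $Q_0$, and choose $f_1,\ldots,f_\mu\in\cN_u$ which give a basis of $\cM_u(Q_0)$. The sections $\Psi(f_j)$ form a holomorphic frame near $Q_0$. It remains to show that the $f_j$ form a basis of the localization of $\cM_u$ at $Q_0$.

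The $f_j$ define a map from $\C[Q^\pm]^\mu[-r]$ to the Koszul complex of $\cN_u$. Let $F^\bullet$ be its cone. This is a bounded complex of free modules of countable rank, and its fibres at all points close to $Q_0$ are exact. Let $Y$ be an irreducible subvariety through $Q_0$. There are points of $Y$ arbitrarily close to $Q_0$ which are generic over a countable field of definition of $Y$ and $F^\bullet$. Hence $F^\bullet\otimes\C(Y)$ is exact. A complex of flat modules over a noetherian ring is exact if its fibres at all primes are exact. So the localization of $F^\bullet$ at $Q_0$ is exact, as required.

\item Take $\lambda=0$. By lemma \ref{lem:algebra}, we have $\cM_u(Q)=\cM(Q)$ for general $Q$, and this is the quotient of $\C[P^\pm,\prod(1-P_i)^{-1}]$ by the Bethe equations. It is reduced by generic smoothness.\qedhere
\end{enumerate}
\end{proof}

For fixed $\xi$, the theorem says that the fibres of the hypergeometric systems along the curve $\lambda\mapsto(q,\Lambda,Q)$ are all identified with the single Hilbert space $E_\xi$. This is the counterpart of purity and polarization in \cite[section 5]{RS}. We finish with a consequence in which the monopole no longer appears.

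\begin{corollary}\label{cor:rank}
Let $\kappa$ be admissible.
\begin{enumerate}
\item Every $q\in\C^*$ and every $\Lambda\in(\C^*)^m$ occur in theorem \ref{theo:main}. This includes the non-equivariant value $\Lambda=(1,\ldots,1)$.
\item For all $q$, $\Lambda$, $Q$ and all $u$ in a chamber, we have $H^j(\dL,\cN_u(Q))=0$ for $j\neq r$ and $\dim\cM_u(Q)=\mu$. The number $\mu$ depends only on $X$ and $\kappa$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $\lambda$ giving the required $q^{1/2}$. The real linear map $\zeta:\R^3\to\C$ is surjective, so we can choose masses giving $\Lambda$. Moving each $\fm_i$ along the line $\ker\zeta$ does not change $\Lambda$, and a general such move makes the masses generic. This proves 1., and also 2. with a number $\mu$ which might depend on the masses.

By theorem \ref{theo:main}, 3., this number does not change when generic masses are moved to generic masses along $\ker\zeta$, for any $\lambda$. As $\lambda$ varies, these lines span $\R^3$. Hence $\mu$ is locally constant on the set of generic masses, and this set is connected.
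\end{proof}

\noindent\textbf{Remark:} For $X=\mathbb P^{m-1}$ and $\kappa=0$, the Bethe equation is $\prod_i(1-\Lambda_iP)=Q$, which is the relation of the equivariant quantum $K$-ring. We obtain a monopole of rank $m$ on $\dM\setminus\{0\}$. For any $X$ and $\kappa=0$ one has $\mu\geq\mathrm{rk}\,K^0(X)$. Indeed, let $I$ be the complement of a maximal cone of the fan, and let $(d_i)_{i\in I}$ be the basis dual to $(D_i)_{i\in I}$. For general $\Lambda$, near the point where $P_i=1$ for all $i\in I$, the Bethe equations read $Q^{d_i}=(1-P_i)\cdot(\text{unit})$. So each maximal cone contributes a solution near the large radius limit.

\begin{thebibliography}{CGV}

\bibitem[Ao]{Ao} K.~Aomoto, \emph{$q$-analogue of de Rham cohomology associated with Jackson integrals. I}, Proc. Japan Acad. Ser. A \textbf{66} (1990).

\bibitem[BJ]{BJ} C.~Bartocci and M.~Jardim, \emph{Hyperk\"ahler Nahm transforms}, in: Algebraic structures and moduli spaces, CRM Proc. Lecture Notes \textbf{38}, Amer. Math. Soc., 2004.

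\bibitem[BL]{BL} J.~Br\"uning and M.~Lesch, \emph{Hilbert complexes}, J. Funct. Anal. \textbf{108} (1992), 88--132.

\bibitem[CGV]{CGV} S.~Cecotti, D.~Gaiotto and C.~Vafa, \emph{$tt^*$ geometry in 3 and 4 dimensions}, JHEP 05 (2014) 055, arXiv:1312.1008.

\bibitem[CW]{CW} S.~Cherkis and R.~Ward, \emph{Moduli of monopole walls and amoebas}, JHEP 05 (2012) 090, arXiv:1202.1294.

\bibitem[FZ]{FZ} A.~Ferrari and D.~Zhang, \emph{Berry connections for 2d $(2,2)$ theories, monopole spectral data \& (generalised) cohomology theories}, arXiv:2311.08454.

\bibitem[Gi]{Gi} A.~Givental, \emph{Permutation-equivariant quantum $K$-theory V. Toric $q$-hypergeometric functions}, arXiv:1509.03903, and \emph{VI. Mirrors}, arXiv:1509.07852.

\bibitem[Ho]{Ho} M.~Hochster, \emph{Rings of invariants of tori, Cohen-Macaulay rings generated by monomials, and polytopes}, Ann. of Math. \textbf{96} (1972), 318--337.

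\bibitem[H\"o]{Hor} L.~H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\overline\partial$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem[IKL]{IKL} E.~Ivanov, S.~Krivonos and O.~Lechtenfeld, \emph{New variant of $N=4$ superconformal mechanics}, JHEP 03 (2003) 014.

\bibitem[IMT]{IMT} H.~Iritani, T.~Milanov and V.~Tonita, \emph{Reconstruction and convergence in quantum $K$-theory via difference equations}, arXiv:1309.3750.

\bibitem[Kr]{Kr} P.~Kronheimer, \emph{Monopoles and Taub-NUT metrics}, M.Sc. thesis, Oxford, 1985.

\bibitem[KW]{KW} H.~Kalf and J.~Walter, \emph{Strongly singular potentials and essential self-adjointness of singular elliptic operators in $C_0^\infty(\R^n\setminus\{0\})$}, J. Funct. Anal. \textbf{10} (1972), 114--130.

\bibitem[Mo]{Mo} T.~Mochizuki, \emph{Doubly periodic monopoles and $q$-difference modules}, arXiv:1902.03551.

\bibitem[RS]{RS} T.~Reichelt and C.~Sevenheck, \emph{Logarithmic Frobenius manifolds, hypergeometric systems and quantum $\cD$-modules}, J. Algebraic Geom. \textbf{24} (2015), 201--281.

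\bibitem[RZ]{RZ} Y.~Ruan and M.~Zhang, \emph{The level structure in quantum $K$-theory and mock theta functions}, arXiv:1804.06552.

\bibitem[Sa]{Sa} C.~Sabbah, \emph{Fourier-Laplace transform of a variation of polarized complex Hodge structure}, J. Reine Angew. Math. \textbf{621} (2008), 123--158.

\bibitem[SI]{SI} \emph{Superconformal index in $D(2,1;\alpha)$-invariant quantum mechanics}, preprint, arXiv:2612.11904.

\bibitem[Ve]{Ve} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyperk\"ahler manifold}, J. Algebraic Geom. \textbf{5} (1996), 633--669.

\end{thebibliography}

\end{document}
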